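\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\HH}{\mathrm{H}}

\title{Lifting Problems and Framings for Branched Covers\\ of Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

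\begin{abstract}
We study the lifting problems for the frame bundle of a complex projective manifold along the Whitehead tower of the orthogonal group. We prove that all of them can be solved at once on a branched cover: every projective manifold of dimension at least two has a smooth finite cover that is stably parallelizable, and whose fundamental group differs from the given one only by a finite kernel. We also determine exactly which real vector bundles become the stable tangent bundle of a generically finite cover. We describe two applications. First, for each connective cover of $BO$, every rational bordism class of positive dimension has a positive multiple that contains a simply connected K\"ahler--Einstein manifold. Second, up to a positive multiple, every rational modular form of positive weight is the Witten genus of such a manifold with a string structure.

\medskip
\noindent\textbf{Keywords}: lifting problem, framing, string structure, branched cover, Witten genus

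\noindent\textbf{MSC 2020}: Primary 57R15, Secondary 14E20, 14F35, 57R20, 58J26
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study lifting problems for the stable frame bundle of a complex projective manifold. The structure group of the stable frame bundle of a manifold $M$ can be lifted, step by step, along the Whitehead tower
\[
O \longleftarrow SO \longleftarrow \mathrm{Spin} \longleftarrow \mathrm{String} \longleftarrow \cdots \longleftarrow *\,.
\]
The obstructions are integral or mod $2$ cohomology classes: $w_1$, $w_2$, $\frac12p_1$, and so on. A solution of all these problems is a stable framing, and if one exists then $M$ is called \emph{stably parallelizable}.

The third lifting problem has a rich geometry. Nikolaus and Waldorf \cite{NW} identify its solutions, the string structures, with non-abelian gerbes for the string 2-group and with trivializations of the Chern--Simons 2-gerbe, and they transgress them to spin structures on the free loop space $LM$. The expected equivariant index of the Dirac operator on $LM$ is the Witten genus of $M$, a modular form.

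For smooth manifolds one solves lifting problems by surgery. For projective manifolds surgery is not available, and already the string condition is very restrictive. For instance, a complete intersection of degrees $d_1,\dots,d_k$ in $\PP^N$, of dimension at least two, is string only if $\sum d_i^2=N+1$. Landweber and Stong showed that its Witten genus then vanishes \cite[p.~87]{HBJ}. This vanishing theorem has been extended to many other ambient manifolds; see \cite{CH,Wi} and the references in \cite{Wi}. We have not found a K\"ahler string manifold of positive dimension with non-zero Witten genus in the literature.

Our main result says that branched covers can take over the role of surgery. We call a finite surjective morphism $f\colon X\to Y$ between projective manifolds a \emph{cover}. We call it \emph{tight} if $\pi_1X\to\pi_1Y$ is surjective with finite kernel.

\begin{maintheorem}\label{th:A}
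Let $Y$ be a projective manifold of dimension at least two. Then $Y$ has a tight cover $f\colon X\to Y$ such that $X$ is stably parallelizable and has ample canonical bundle. More generally, for every holomorphic vector bundle $E$ over $Y$ there is a tight cover with ample canonical bundle such that $TX$ and $f^*E$ are stably isomorphic as real vector bundles. If $Y$ is simply connected, then $X$ can be chosen simply connected.
\end{maintheorem}

Theorem \ref{th:A} is an integral statement: all torsion obstructions disappear together with the Pontryagin classes. It is stated and proved in the main text as Theorem \ref{th:bundle}. It may be compared with the theorem of Deligne and Sullivan that closed hyperbolic manifolds have stably parallelizable unbranched covers \cite{Su}. There the obstructions are torsion from the start, whereas here they are not, and branching cannot be avoided. In dimension two, particular simply connected spin surfaces of general type and signature zero were found by Moishezon, Robb and Teicher \cite{MT,MRT}; such surfaces are stably parallelizable.

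It is natural to ask which other real vector bundles, holomorphic or not, can be turned into tangent bundles. We call a rational cohomology class \emph{algebraic} if it is a rational combination of classes of subvarieties.

\begin{maintheorem}\label{th:B}
Let $Y$ be a projective manifold of dimension at least two, and let $\xi$ be a topological real vector bundle over $Y$. The following are equivalent:
\begin{enumerate}
\item[(i)] There is a surjective, generically finite morphism $f\colon X\to Y$ from a projective manifold such that $TX$ is stably isomorphic to $f^*\xi$.
\item[(ii)] The rational Pontryagin classes of $\xi$ are algebraic.
\end{enumerate}
\end{maintheorem}

This is Theorem \ref{th:alteration} below. Its proof combines Theorem \ref{th:A} with a result of Bhatt \cite{Bh} on killing torsion classes.

The proof of Theorem \ref{th:A} proceeds as follows. First, we observe that relative tangent bundles add up under fibre products over a projective space, and that such fibre products are tight when they are in general position (Section \ref{sec:covers}). Second, we pass to a cover on which all relevant $K$-theory classes are polynomials in classes pulled back from $\PP^1$. Third, we remove the monomials one at a time, using covers of $\PP^j$ whose real relative tangent bundle is concentrated on the top cell (Section \ref{sec:pure}). The main difficulty is that these \emph{pure covers} are needed with both signs, while branching along an ample divisor produces only one sign. We construct them in Section \ref{sec:existence}.

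Several of our tools are classical. The second step is a variant of the covering tricks of Bloch--Gieseker and Kawamata \cite{BG,Ka}. Fundamental groups are controlled by Deligne's method for the connectedness theorem; see \cite{FL}. For $j=2$ the missing sign is supplied by the surfaces of Moishezon and Teicher \cite{MT}. For $j\geq4$ we branch along a diagonal of negative self-intersection. This idea goes back to the surfaces of Kodaira, Atiyah and Hirzebruch \cite{Ko,At,Hi}; we apply it to the fibre square of a $\PP^1$-bundle instead of the square of a curve.

In Section \ref{sec:string} we present an application to string structures and their higher analogues. We write $BO\langle4\ell\rangle$ for the $(4\ell-1)$-connected cover of $BO$, so that $BO\langle8\rangle=B\mathrm{String}$.

\begin{maintheorem}\label{th:C}
Let $n\geq2$ be even and $\ell\geq1$. Every rational $BO\langle4\ell\rangle$-bordism class of real dimension $2n$ has a positive multiple that is represented by a simply connected projective manifold with ample canonical bundle. In particular, every rational modular form of weight $n$ has a positive multiple that is the Witten genus of a simply connected K\"ahler--Einstein string manifold.
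\end{maintheorem}

Theorem \ref{th:C} is proved as Theorem \ref{th:bordism} and Corollary \ref{co:witten}. It shows that no vanishing theorem for the Witten genus can follow from the K\"ahler condition alone. It does not decide the K\"ahler case of Stolz's conjecture \cite{St96,De}, which predicts that the Witten genus of a string Fano manifold vanishes: our K\"ahler--Einstein metrics have negative Ricci curvature.

\section{Branched Covers and their Tangent Bundles}\label{sec:covers}

In this section we fix our conventions and provide two basic constructions of covers. A \emph{projective manifold} is a smooth, connected, complex projective variety. Dimensions of varieties are complex dimensions. We write $K(Y)$ for topological $K$-theory, and
\[
r\colon K(Y)\to\KO(Y)
\]
for the homomorphism that takes a complex vector bundle to the stable class of its underlying real bundle. We often omit pullbacks along covers from the notation.

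\begin{definition}
The \emph{defect} of a cover $f\colon X\to Y$ is $\tau(f):=r(TX)-f^*r(TY)\in\KO(X)$.
\end{definition}

We have $\tau(f\circ f')=\tau(f')+f'^*\tau(f)$, and compositions of tight covers are tight. Unbranched covers have defect zero. If $\pi_1X$ is finite, then the universal cover of $X$ is again a projective manifold.

We need the following special case of the Lefschetz theorem with large fibres.

\begin{theorem}[{\cite[Part II, Section 1.1]{GM}}]\label{th:GM}
Let $Z$ be a smooth connected quasi-projective variety of dimension $m$, and let $\Phi$ be a morphism from $Z$ to a projective space, not necessarily proper. Suppose that the fibres of $\Phi$ have dimension at most one, and that those of dimension one lie over a set of dimension at most $m-2$. If $H$ is a general linear subspace of codimension $c$, then $\pi_i(\Phi^{-1}H)\to\pi_i(Z)$ is bijective for $i<m-c$.
\end{theorem}

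\begin{proposition}\label{prop:base}
Let $\psi\colon V\to\PP^N$ be a cover with $V$ simply connected. Let $Y$ be a projective manifold, and let $\varphi\colon Y\to\PP^N$ be a morphism whose image has dimension at least two. For general $g\in GL_{N+1}(\C)$ the fibre product
\[
Y_g:=\{(y,v)\in Y\times V \mid g\varphi(y)=\psi(v)\}
\]
is a projective manifold, and $Y_g\to Y$ is a tight cover of degree $\deg\psi$. Its defect and its ramification divisor are the pullbacks of those of $\psi$. Over $Y_g$ we have $\varphi^*\OO(1)\cong\psi^*\OO(1)$.
\end{proposition}

We call $Y_g\to Y$ a \emph{base change of $\psi$ along $\varphi$}.

\begin{proof}
By Kleiman's theorem \cite{Kl}, the map $g\varphi\times\psi$ is transverse to the diagonal of $\PP^N\times\PP^N$ for general $g$. Thus $Y_g$ is smooth, and $TY_g=TY+TV-T\PP^N$ in $K(Y_g)$. The projection to $Y$ is finite and flat of degree $\deg\psi$. It remains to show that $Y_g$ is connected and that the cover is tight.

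We cut $Y$ by general very ample divisors down to a surface $S$. Then $\varphi|_S$ is generically finite. For general $g$ the preimages in $Y_g$ of all intermediate intersections are smooth, again by Kleiman's theorem, and each is an ample divisor in the previous one. By the Lefschetz hyperplane theorem, $S\subset Y$ and $S_g\subset Y_g$ induce bijections on $\pi_0$ and $\pi_1$. We may therefore assume that $Y=S$.

Let $S^\times$ and $V^\times$ be the complements of the zero sections in $\varphi^*\OO(-1)$ and $\psi^*\OO(-1)$. Both come with maps to $\C^{N+1}\setminus0$, which together define a morphism
\[
\Phi\colon Z:=(S^\times\times V^\times)/\C^\times\to\PP^{2N+1}.
\]
Here $\dim Z=N+3$. Since $\varphi$ contracts only finitely many curves, the positive-dimensional fibres of $\Phi$ are curves, and they lie over a set of dimension at most $N+1$. The graphs of the elements $g\in GL_{N+1}(\C)$ form an open set of linear subspaces of codimension $N+1$, and the preimage of the graph of $g$ is $S_g$. By Theorem \ref{th:GM}, $S_g$ is connected and $\pi_1S_g\cong\pi_1Z$.

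Finally, $Z$ is a $\C^\times$-bundle over $S\times V$ whose Euler class restricts to $\pm c_1(\psi^*\OO(1))$ on $V$. This class is non-zero on $\pi_2V=\HH_2(V,\Z)$. The homotopy sequence of the bundle shows that $\pi_1Z\to\pi_1(S\times V)=\pi_1S$ is surjective with finite cyclic kernel.
\end{proof}

The second construction is a form of the splitting principle.

\begin{lemma}\label{lem:flag}
Let $E_1,\dots,E_s$ be holomorphic vector bundles over a projective manifold $Y$ of dimension $n\geq2$. There is a tight cover $Y'\to Y$ such that $TY'$ and the pullbacks of the $E_i$ are, in $K(Y')$, integral combinations of holomorphic line bundles.
\end{lemma}

\begin{proof}
Let $F\to Y$ be the fibre product of the complete flag bundles of $TY,E_1,\dots,E_s$, and let $d$ be its relative dimension. Then $\pi_1F=\pi_1Y$, and $TF$ and the $E_i$ are sums of holomorphic line bundles in $K(F)$.

Let $A$ be the $(n+1)$-st power of a very ample line bundle over $F$. The members of $|A|$ that contain a given subvariety of positive dimension form a linear subspace of codimension at least $n+2$. The fibres over $Y$ form an $n$-dimensional family. Hence a general member of $|A|$ contains no positive-dimensional component of any fibre, and so it lowers the dimension of every fibre by one. The same argument applies to the subsequent intersections. After $d$ steps we obtain a smooth $Y'\subset F$ that is finite and surjective over $Y$. By the Lefschetz hyperplane theorem it is connected with $\pi_1Y'=\pi_1F$. Moreover, $TY'=TF-dA$ in $K(Y')$.
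\end{proof}

\section{Pencils and Pure Covers}\label{sec:pure}

In this section we introduce a supply of $K$-theory classes that is large enough to express all holomorphic bundles on a suitable cover, and simple enough that its members can be realized as defects.

\subsection{Splitting Line Bundles into Pencils}

By a \emph{pencil} on $Y$ we mean a morphism $u\colon Y\to\PP^1$. Given a finite family of pencils $u_a$, we put
\[
x_a:=u_a^*\OO(1)-1\in K(Y)\qquad\text{and}\qquad x_I:=\prod_{a\in I}x_a
\]
for a set $I$ of indices. We have $x_a^2=0$. The Chern character $\ch(x_I)=\prod_{a\in I}c_1(u_a^*\OO(1))$ is homogeneous of degree $2|I|$. Whenever we pass to a cover, we pull back the given pencils and allow ourselves to add new ones.

\begin{definition}
Let $M$ be a positive integer. A holomorphic line bundle is \emph{$M$-split} if it is isomorphic to $\bigotimes_au_a^*\OO(Mk_a)$ for some integers $k_a$. An \emph{$M$-polynomial} is a class $\sum_Ic_Ix_I\in K(Y)$ with integers $c_I$ that are divisible by $M$ for all $I\neq\emptyset$.
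\end{definition}

An $M$-split line bundle has the class $\prod_a(1+Mk_ax_a)$, so it is an $M$-polynomial. We identify $\PP^N$ with the $N$-th symmetric power of $\PP^1$ and consider the cover
\[
\sigma_M\colon(\PP^1)^N\to\PP^N,\qquad(z_1,\dots,z_N)\mapsto\{z_1^M,\dots,z_N^M\}
\]
of degree $N!\,M^N$. It satisfies $\sigma_M^*\OO(1)=\OO(M,\dots,M)$. Since the 2-sphere is stably parallelizable, the Euler sequence gives
\begin{equation}\label{eq:sigma}
\tau(\sigma_M)=-(N+1)\,r(\sigma_M^*\OO(1)).
\end{equation}

\begin{lemma}\label{lem:split}
Let $L_1,\dots,L_s$ be holomorphic line bundles over a projective manifold $Y$ of dimension at least two, and let $M\geq1$. There is a tight cover of $Y$ on which all $L_i$ are $M$-split, and whose defect is the image under $r$ of an $M$-polynomial.
\end{lemma}

\begin{proof}
We may assume that the $L_i$ are very ample, since every line bundle is a quotient of two such. We perform successive base changes of $\sigma_M$ along the morphisms defined by the $L_i$, and add the coordinates of the factors $(\PP^1)^N$ to our pencils. The claim follows from Proposition \ref{prop:base} and \eqref{eq:sigma}.
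\end{proof}

\subsection{Pure Covers}

For a projective manifold $V$ of dimension $j$ we denote by $t_V\in K(V)$ the pullback of the generator of $\widetilde K(S^{2j})$ along a map of degree one. We normalize it by $\int_V\ch(t_V)=1$. A map $V\to V'$ of degree $e$ pulls $t_{V'}$ back to $e\,t_V$. For $(\PP^1)^j$ this class is $x_1\cdots x_j$.

We draw two conclusions about a monomial $x_I$ on a projective manifold $Y$, and the associated morphism $u_I\colon Y\to(\PP^1)^I$. First, $x_I$ is pulled back from the sphere $S^{2|I|}$. Second, $x_I=0$ unless $u_I$ is surjective.

\begin{definition}
Let $j\geq2$ be even. A cover $\psi\colon V\to\PP^j$ is \emph{pure of weight} $\delta\in\Q$ if $V$ is simply connected and
\[
\tau(\psi)=r(k\,t_V)\qquad\text{for an integer $k$ with}\quad k=\delta\cdot\deg\psi.
\]
\end{definition}

If $\delta$ is an integer, this says that $\tau(\psi)=\delta\cdot\psi^*r(t_{\PP^j})$. If the condition on the defect holds but $\pi_1V$ is only finite, then the universal cover of $V$ is pure of the same weight.

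\begin{lemma}\label{lem:add}
If $\PP^j$ has pure covers of weights $\delta$ and $\delta'$, then it has one of weight $\delta+\delta'$.
\end{lemma}

\begin{proof}
Let the covers have degrees $e,e'$, and put $k=\delta e$ and $k'=\delta'e'$. By Proposition \ref{prop:base}, a base change $V''$ of one along the other has finite fundamental group. It has degree $ee'$ over $\PP^j$, and its defect is $r((ke'+k'e)t_{V''})$.
\end{proof}

\begin{theorem}\label{th:pure}
For every even $j\geq2$ there is a positive integer $m_j$ such that $\PP^j$ has pure covers of the weights $m_j$ and $-m_j$.
\end{theorem}

We prove Theorem \ref{th:pure} in Section \ref{sec:existence} by induction on $j$. The following consequence is also used in the inductive step, and so we state it with precise hypotheses.

\begin{proposition}\label{prop:realize}
Let $k\geq1$, suppose that Theorem \ref{th:pure} holds for all even $j\leq k$, and put
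\[
M_k:=2\prod_{2\leq j\leq k,\ j\text{ even}}j!\,m_j.
\]
Let $Y$ be a projective manifold of dimension at least two, and let $\eta=\sum_{|I|\leq k}c_Ix_I$ be an $M_k$-polynomial on $Y$. Then there is a tight cover $f\colon X\to Y$ with $\tau(f)=f^*r(\eta)$.
\end{proposition}

\begin{proof}
Defects add under composition, so it suffices to treat one term $c_Ix_I$. Put $j:=|I|$. The constant term is killed by $r$. If $j$ is odd, then $\KO(S^{2j})$ is $\Z/2$ or zero, and $r(c_Ix_I)=0$ because $c_I$ is even. If $u_I$ is not surjective, then $x_I=0$.

In the remaining case, $\varphi:=\sigma_1\circ u_I\colon Y\to\PP^j$ is surjective, $j\geq2$ is even, and $\varphi^*t_{\PP^j}=j!\,x_I$. A base change along $\varphi$ of a pure cover of weight $\pm m_j$ is a tight cover with defect $\pm j!\,m_j\,r(x_I)$. We choose the sign of $c_I$ and repeat this $|c_I|/(j!\,m_j)$ times.
\end{proof}

\section{Existence of Pure Covers}\label{sec:existence}

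In this section we prove Theorem \ref{th:pure}. By Lemma \ref{lem:add} it suffices to find, for each even $j$, one pure cover of positive weight and one of negative weight. Indeed, two positive rational numbers have a common integral multiple.

\subsection{Pure Covers of the Plane}

Let $\psi\colon V\to\PP^2$ be a cover with $V$ simply connected, and suppose that the class of its ramification divisor is divisible by two in $\HH^2(V,\Z)$. Then $w_1$ and $w_2$ of $\tau(\psi)$ vanish. Since $\pi_3BO=0$, the class $\tau(\psi)$ is trivial over the 3-skeleton, and so it is pulled back from $S^4$. The map $r\colon\widetilde K(S^4)\to\KO(S^4)$ is surjective, and $\int_Vp_1(r(t_V))=2$. We conclude that $\psi$ is pure of weight
\begin{equation}\label{eq:weight2}
\delta=\frac1{2\deg\psi}\int_Vp_1(\tau(\psi)).
\end{equation}

Let $h$ denote the hyperplane class. The double plane branched along a smooth quartic is simply connected and has defect $r(\OO(2)-\OO(4))$. Its ramification class is $2h$, and $p_1$ of its defect is $-12h^2$. Thus it is pure of weight $-6$. For the other sign we use the following surfaces.

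\begin{theorem}[Moishezon--Teicher \cite{MT}]
Let $a,b\geq5$ be coprime. Embed $\PP^1\times\PP^1$ by $\OO(a,b)$, and let $\psi\colon X_{ab}\to\PP^2$ be the Galois closure of a generic projection. Then $X_{ab}$ is a smooth, simply connected surface. The map $\psi$ is finite of degree $(2ab)!$, and it is ramified with index two over a curve of degree $6ab-2a-2b$. The signature of $X_{ab}$ is
\[
\tfrac13(2ab)!\,(ab-3a-3b+5).
\]
\end{theorem}

We take $(a,b)=(6,7)$. By the signature theorem $p_1(X_{ab})=8h^2$, and so $p_1(\tau(\psi))=5h^2$. Twice the ramification class is $226h$. Since $\HH^2(X_{ab},\Z)$ is torsion-free, the ramification class is $113h$.

Now let $V$ be the universal cover of a base change of $\psi$ along itself. By Proposition \ref{prop:base}, $V$ is a cover of $\PP^2$ with ramification class $226h$, and $p_1$ of its defect is $10h^2$. By \eqref{eq:weight2} it is pure of weight $5$. This proves Theorem \ref{th:pure} for $j=2$.

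\subsection{Pure Covers in Higher Dimensions}

Let $j\geq4$ be even, and suppose that Theorem \ref{th:pure} holds in all smaller even dimensions. We put $M:=M_{j-1}$. Our construction depends on an integer $a\geq1$ and a sign $\epsilon=\pm1$. It is important that $M$ depends on neither.

Let $B:=(\PP^1)^{j-2}$, with coordinate pencils $b_1,\dots,b_{j-2}$, and let $L:=\OO(\epsilon a,a,\dots,a)$. We consider the $\PP^1$-bundle and its fibre square
\[
P:=\PP(\OO\oplus L)\to B\qquad\text{and}\qquad W:=P\times_BP.
\]
They have dimensions $j-1$ and $j$. We denote by $q_1,q_2\colon W\to P$ the projections, and by $\Delta\cong P$ the diagonal, which is a smooth divisor in $W$. We record three facts.
\begin{enumerate}
\item[(a)] The Picard group of $W$ is generated by pullbacks along $q_1$ and $q_2$.
\item[(b)] Let $\Theta$ be the relative tangent bundle of $P\to B$. In $K(W)$ the class $TW=TB+q_1^*\Theta+q_2^*\Theta$ is a sum of line bundles, each of which is pulled back along $q_1$ or $q_2$.
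\item[(c)] The normal bundle of $\Delta$ is $\Theta$. It has degree two on the fibres of $P\to B$, and $c_1(\Theta)^2=c_1(L)^2$. Since $j$ is even,
\begin{equation}\label{eq:Delta}
\int_W[\Delta]^j=\int_Pc_1(\Theta)^{j-1}=2\int_Bc_1(L)^{j-2}=2\epsilon\,(j-2)!\,a^{j-2}.
\end{equation}
\end{enumerate}

We choose very ample line bundles $A_1,\dots,A_s$ that generate the Picard group of $P$, with associated embeddings $\varphi_k\colon P\to\PP^{N_k}$. We arrange that $A_1$ is the $(j-1)$-st power of a very ample line bundle of degree one on the fibres $P_b$. Then every $\varphi_1(P_b)$ spans a linear subspace of dimension $j-1$.

Let $\widetilde W\to W$ be obtained by successive base changes of $\sigma_{2M}$ along the $2s$ morphisms $\varphi_k\circ q_i$. By (a), every line bundle over $W$ becomes $2M$-split on $\widetilde W$. We choose the translations general enough that Proposition \ref{prop:base} also applies, at each step, to the preimage of $\Delta$. Since $\Delta$ is simply connected, its scheme-theoretic preimage $\widetilde\Delta\subset\widetilde W$ is then a smooth connected divisor with finite fundamental group.

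For $i=1,2$ let $v_i$ be the first of the pencils introduced by the base change along $\varphi_1\circ q_i$. We put
\[
\rho:=(b_1,\dots,b_{j-2},v_1,v_2)\colon\widetilde W\to(\PP^1)^j.
\]

\begin{lemma}\label{lem:rho}
For general translations, $\rho$ is finite and $\deg\rho\leq(j-1)^2\deg(\widetilde W/W)$.
\end{lemma}

\begin{proof}
For $z\in\PP^1$, the image of $\{z\}\times(\PP^1)^{N_1-1}$ under $\sigma_{2M}$ is a hyperplane $H_z\subset\PP^{N_1}$. These hyperplanes form a curve in the dual projective space. The hyperplanes that contain a given $\varphi_1(P_b)$ form a subspace of codimension $j$. As $\dim B=j-2$, those that contain some $\varphi_1(P_b)$ form a closed set of codimension at least two. A general translate of this set misses the curve. Thus we may assume that no $g_i\varphi_1(P_b)$ lies in any $H_z$, where $g_i$ is the translation used for $\varphi_1\circ q_i$.

Suppose that $\rho$ contracts an irreducible curve. Its image in $W$ is a curve in some $P_b\times P_b$, and is therefore mapped onto $P_b$ by some $q_i$. Since $v_i$ has a constant value $z$ on the curve, we get $g_i\varphi_1(P_b)\subset H_z$, a contradiction. So $\rho$ is finite.

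The line bundle $q_i^*A_1$ is a product of line bundles of pencils with positive exponents, one of which is $v_i^*\OO(1)$. Hence $q_i^*A_1\otimes v_i^*\OO(-1)$ is nef. The degree of $\rho$ is the intersection number of the classes of its $j$ pencils. It does not decrease if we replace the class of $v_i$ by $c_1(q_i^*A_1)$. The resulting number is $(j-1)^2\deg(\widetilde W/W)$, because $A_1$ has degree $j-1$ on $P_b$.
\end{proof}

Since $\OO(\widetilde\Delta)$ is $2M$-split, it is the square of an $M$-split line bundle $\mathcal L$. Let $Y\to\widetilde W$ be the associated double cover, branched along $\widetilde\Delta$. It is a projective manifold, cut out in the total space of $\mathcal L$ by a section of $\mathcal L^2$. Hence
\begin{equation}\label{eq:double}
TY=T\widetilde W+\mathcal L-\mathcal L^2\qquad\text{in }K(Y).
\end{equation}

\begin{lemma}\label{lem:pi1}
The fundamental group of $Y$ is finite.
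\end{lemma}

\begin{proof}
Let $R\cong\widetilde\Delta$ be the ramification divisor. It suffices to show that $\pi_1R\to\pi_1Y$ is surjective. Let $Y\to B'\to B$ be the Stein factorization. Over a dense Zariski open set $B^\circ\subset B'$, the restrictions $Y^\circ$ and $R^\circ$ of $Y$ and $R$ are smooth and proper, and hence fibre bundles.

A fibre $F$ of $Y^\circ$ is a connected surface that is finite over some $P_b\times P_b$. The curve $R\cap F$ is ample in $F$, since twice it is the pullback of the diagonal. By the Lefschetz hyperplane theorem, $R\cap F$ is connected and $\pi_1(R\cap F)\to\pi_1F$ is surjective. Comparing the homotopy sequences of the two bundles, we see that $\pi_1R^\circ\to\pi_1Y^\circ$ is surjective. The map $\pi_1Y^\circ\to\pi_1Y$ is surjective as well, and the composite factors through $\pi_1R$.
\end{proof}

Now we consider the cover
\[
\psi_0\colon Y\longrightarrow\widetilde W\stackrel{\rho}{\longrightarrow}(\PP^1)^j\stackrel{\sigma_M}{\longrightarrow}\PP^j.
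\]
The line bundle $\psi_0^*\OO(1)$ is $M$-split. By Lemma \ref{lem:rho},
\begin{equation}\label{eq:degree}
\deg\psi_0\leq C\cdot\deg(Y/W)\qquad\text{with}\qquad C:=j!\,M^j(j-1)^2.
\end{equation}
The constant $C$ is independent of $a$. By \eqref{eq:sigma} and \eqref{eq:double} we have $\tau(\psi_0)=r(\theta)$, where
\[
\theta:=TW-\sum_{i,k}(N_k+1)\,q_i^*A_k+\mathcal L-\mathcal L^2-(j+1)\,\psi_0^*\OO(1).
\]
By (b), this is an integral combination of $M$-split line bundles, and so an $M$-polynomial.

Since $\dim Y=j$, the monomials $x_I$ with $|I|>j$ vanish, and those with $|I|=j$ are integral multiples of $t_Y$. Thus we can write
\[
\theta=\eta+\kappa\,t_Y,
\]
where $\eta$ is an $M$-polynomial involving only monomials with $|I|\leq j-1$, and $\kappa=\int_Y\ch_j(\theta)$ is an integer. We apply Proposition \ref{prop:realize} to $-\eta$ and obtain a tight cover $V\to Y$. The composite $V\to\PP^j$ has as its defect the pullback of $r(\kappa\,t_Y)$. By Lemma \ref{lem:pi1} the group $\pi_1V$ is finite. Hence the universal cover of $V$ is a pure cover of $\PP^j$ of weight $\delta=\kappa/\deg\psi_0$.

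It remains to compute $\kappa$. The first two terms of $\theta$ are combinations of line bundles pulled back from $P$. They do not contribute to $\ch_j$, because $\dim P=j-1$. We have $2c_1(\mathcal L)=[\widetilde\Delta]$. With \eqref{eq:Delta} we obtain
\[
j!\,\delta=-2\epsilon\,(1-2^{-j})\,(j-2)!\,a^{j-2}\cdot\frac{\deg(Y/W)}{\deg\psi_0}-(j+1).
\]
For $\epsilon=1$ this is negative. For $\epsilon=-1$ and large $a$ it is positive, since by \eqref{eq:degree} the fraction is at least $1/C$. This finishes the proof of Theorem \ref{th:pure}. \qed

\section{Solving Lifting Problems on Covers}\label{sec:lifting}

In this section $Y$ is a projective manifold of dimension $n\geq2$, and $M_n$ is the integer of Proposition \ref{prop:realize}. We first prove Theorem \ref{th:A} for polynomials in pencils, and then reduce the other statements to this case.

\begin{proposition}\label{prop:poly}
Let $\eta$ be an $M_n$-polynomial on $Y$. There is a tight cover $f\colon X\to Y$ with $r(TX)=f^*r(\eta)$.
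\end{proposition}

\begin{proof}
By Lemma \ref{lem:flag} there is a tight cover $Y_1$ whose tangent bundle is a combination of line bundles. By Lemma \ref{lem:split} there is a further tight cover $Y_2$ with $r(TY_2)=r(\eta')$ for an $M_n$-polynomial $\eta'$. Monomials with $|I|>n$ vanish. So Proposition \ref{prop:realize} applies to $\eta-\eta'$ and yields the cover $X\to Y_2$.
\end{proof}

\begin{lemma}\label{lem:ample}
There is a tight cover $X\to Y$ with defect zero such that $K_X$ is ample.
\end{lemma}

\begin{proof}
We embed $Y$ into some $\PP^N$. The pullback of $T\PP^N$ along $\sigma_{M_N}$ is an $M_N$-polynomial on $(\PP^1)^N$. We apply Proposition \ref{prop:poly} to it and pass to the universal cover. This gives a cover $\psi\colon V\to\PP^N$ of degree at least two, with defect zero and with $V$ simply connected.

By a theorem of Ein \cite{Ein}, the ramification divisor $R$ of a cover of $\PP^N$ of degree at least two is ample. Hence $R-\gamma h$ is nef for some rational $\gamma>0$, where $h$ is the hyperplane class. After $m$ successive base changes of $\psi$, we obtain a tight cover $X\to Y$ with defect zero. Its canonical class is the sum of a nef class and the pullback of $K_Y+m\gamma h$. For large $m$ it is ample.
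\end{proof}

\begin{theorem}\label{th:bundle}
For every holomorphic vector bundle $E$ over $Y$ there is a tight cover $f\colon X\to Y$ with $K_X$ ample and $r(TX)=f^*r(E)$. If $Y$ is simply connected, then $X$ can be chosen simply connected.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:flag} and \ref{lem:split}, $E$ becomes an $M_n$-polynomial on a tight cover. We apply Proposition \ref{prop:poly} and then Lemma \ref{lem:ample}. If $Y$ is simply connected, then $\pi_1X$ is finite and we pass to the universal cover.
\end{proof}

The case of a trivial bundle $E$ gives the first assertion of Theorem \ref{th:A}. The next result allows us to stop at any stage of the Whitehead tower, and to prescribe what remains.

\begin{proposition}\label{prop:pontryagin}
Let $\alpha_k\in\HH^{4k}(Y,\Q)$, $k\geq1$, be algebraic classes, and suppose that $\alpha_k=0$ for $k<\ell$. There is a tight cover $f\colon X\to Y$ with $K_X$ ample such that $TX$ is stably trivial over the $(4\ell-1)$-skeleton, and $p_k(X)=f^*\alpha_k$ in rational cohomology for all $k$. If $Y$ is simply connected, then $X$ can be chosen simply connected.
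\end{proposition}

\begin{proof}
Newton's identities give polynomials $\beta_k$ in $\alpha_1,\dots,\alpha_k$ with the following property: a class $r(\eta)$ has the rational Pontryagin classes $\alpha_k$ if and only if $\ch_{2k}(\eta)=\beta_k$ for all $k\geq1$. The $\beta_k$ are algebraic, and they vanish for $k<\ell$.

Every algebraic class is a rational combination of Chern characters of holomorphic vector bundles \cite[Example 15.2.16]{Fu}. On a tight cover provided by Lemma \ref{lem:flag}, each $\beta_k$ with $k\geq\ell$ is therefore a rational combination of classes $c_1(L)^{2k}$ of holomorphic line bundles. Let $D$ be a common denominator of the coefficients. By Lemma \ref{lem:split} we may assume that these line bundles are $DM_n$-split. Then
\[
\beta_k=\sum_{|I|=2k}c_I\,\ch(x_I)
\]
with integers $c_I$ divisible by $M_n$. Let $\eta$ be the sum of all terms $c_Ix_I$ for $k\geq\ell$. Each of them is pulled back from a sphere of dimension at least $4\ell$, so $r(\eta)$ is trivial over the $(4\ell-1)$-skeleton. We conclude as in the proof of Theorem \ref{th:bundle}.
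\end{proof}

For Theorem \ref{th:B} we have to deal with torsion classes that need not come from holomorphic bundles. An \emph{alteration} is a surjective, generically finite morphism between projective manifolds. We use the following theorem of Bhatt \cite[Theorem 1.1]{Bh}: a cohomology class of positive degree on a complex variety, with coefficients in a finite abelian group, is killed by a finite surjective morphism. Resolving the singularities of a dominating component, we see that on a projective manifold such a class is killed by an alteration.

\begin{lemma}\label{lem:torsion}
Every torsion class $t\in\KO(Y)$ is killed by an alteration.
\end{lemma}

\begin{proof}
If $mt=0$, then $t$ is the Bockstein of a class in $\KO{}^{-1}(Y;\Z/m)$. This class is represented by a based map from $Y$ to a connected infinite loop space with finite homotopy groups. Suppose that the map lifts to the $(i-1)$-connected cover of that space, for some $i\geq1$. The obstruction to lifting it to the $i$-connected cover lies in $\HH^i(Y,\pi_i)$, and so it vanishes after an alteration. After $2n$ such steps the map lifts to a $2n$-connected space, and is thus null-homotopic.
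\end{proof}

\begin{theorem}\label{th:alteration}
Let $\xi$ be a topological real vector bundle over $Y$. There is an alteration $f\colon X\to Y$ with $TX$ stably isomorphic to $f^*\xi$ if and only if the rational Pontryagin classes of $\xi$ are algebraic.
\end{theorem}

\begin{proof}
If $f$ exists, then $\deg f\cdot p_k(\xi)=f_*p_k(X)$ is algebraic. Conversely, suppose that the classes $p_k(\xi)$ are algebraic. Proposition \ref{prop:pontryagin} provides a cover $X_1\to Y$ such that $TX_1$ and the pullback of $\xi$ have the same rational Pontryagin classes. Their difference in $\KO(X_1)$ is then a torsion class. By Lemma \ref{lem:torsion} it is killed by an alteration $g\colon X_2\to X_1$. Over $X_2$ the pullback of $\xi$ is stably isomorphic to the holomorphic bundle $g^*TX_1$. We apply Theorem \ref{th:bundle} to this bundle.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[(i)] Theorem \ref{th:A} fails for compact K\"ahler manifolds. A K3 surface without curves has no non-trivial finite cover, since the branch locus would be a curve, and its signature is $-16$.
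\item[(ii)] One cannot ask for an isomorphism of complex bundles. The difference $K_X-f^*K_Y$ is effective, and so $c_1(X)$ cannot be prescribed.
\item[(iii)] The degrees are necessarily large. If $X\to\PP^n$ is a stably parallelizable cover, then the Dirac operator of $X$ twisted by $\OO(1)$ has index $\deg(X/\PP^n)/n!$. Hence the degree is divisible by $n!$.
\item[(iv)] We do not know whether the alteration in Theorem \ref{th:alteration} can always be chosen finite.
\end{enumerate}
\end{remark}

\section{Application to String Structures}\label{sec:string}

We recall that a manifold admits a $BO\langle4\ell\rangle$-structure if and only if its tangent bundle is stably trivial over the $(4\ell-1)$-skeleton. For $\ell=1$ this is a spin structure, and for $\ell=2$ it is a string structure. Let $n\geq2$ be even. The rational $BO\langle4\ell\rangle$-bordism group in real dimension $2n$ is identified, by the Pontryagin numbers $p_J$, with the space of all families $(c_J)$ of rational numbers. Here $J$ runs over the partitions of $n/2$ into parts of size at least $\ell$.

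In order to apply Proposition \ref{prop:pontryagin}, we need a connected manifold carrying algebraic classes with prescribed products.

\begin{lemma}\label{lem:numbers}
For every such family $(c_J)$ there are a simply connected projective manifold $Y$ of dimension $n$ and algebraic classes $\alpha_k\in\HH^{4k}(Y,\Q)$, zero for $k<\ell$, such that
\[
\int_Y\prod_{k\in J}\alpha_k=c_J\qquad\text{for all }J.
\]
\end{lemma}

\begin{proof}
Let $B:=(\PP^1)^{n-1}$, and let $y_1,\dots,y_{n-1}\in\HH^2(B,\Z)$ be the standard generators. Consider one of our partitions $J=(k_1,\dots,k_s)$. We choose square-free monomials $\mu_{J,1},\dots,\mu_{J,s}$ in pairwise disjoint sets of generators, where $\mu_{J,i}$ has $2k_i-1$ factors. This leaves $s-1$ generators; let $H_J$ be their sum. We choose a smooth divisor $Z_J\subset B$ of class $H_J$, which is empty if $s=1$.

Let $Y$ be the blow-up of $B\times\PP^1$ along the submanifolds $Z_J\times\{z_J\}$, for pairwise distinct points $z_J\in\PP^1$. It is simply connected. The strict transforms $D_J$ of the fibres $B\times\{z_J\}$ are pairwise disjoint copies of $B$, and the normal bundle of $D_J$ has the class $-H_J$. For rational numbers $e_{J,i}$ we put
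\[
\gamma_{J,k}:=\sum_{i\,:\,k_i=k}e_{J,i}\,\mu_{J,i}\qquad\text{and}\qquad\alpha_k:=\sum_J[D_J]\cdot\gamma_{J,k}.
\]
For a partition $J'$ with $s'$ parts we obtain
\[
\int_Y\prod_{k\in J'}\alpha_k=\sum_J\int_B(-H_J)^{s'-1}\prod_{k\in J'}\gamma_{J,k}.
\]
A product in the $J$-th summand has non-zero integral only if it contains each $\mu_{J,i}$ exactly once. This forces $J=J'$. In that case the summand is a non-zero integral multiple of $e_{J,1}\cdots e_{J,s}$. So the $e_{J,i}$ can be chosen to give the values $c_J$.
\end{proof}

\begin{theorem}\label{th:bordism}
Every rational $BO\langle4\ell\rangle$-bordism class of real dimension $2n$ has a positive integral multiple that is represented by a simply connected projective manifold with ample canonical bundle.
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:pontryagin} to the manifold and the classes of Lemma \ref{lem:numbers}. The resulting manifold $X$ admits a $BO\langle4\ell\rangle$-structure, and $p_J[X]=\deg(X/Y)\cdot c_J$ for all $J$.
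\end{proof}

We note two consequences. A closed manifold is \emph{almost parallelizable} if its tangent bundle is trivial away from a point. For $\ell=n/2$ the only Pontryagin number is $p_{n/2}$, and the signature is a non-zero multiple of it. This gives the following algebraic counterparts of the Milnor--Kervaire manifolds.

\begin{corollary}
In every even complex dimension $n\geq2$ there are simply connected, almost parallelizable projective manifolds of positive signature, and also of negative signature.
\end{corollary}

Next we take $\ell=2$. The Witten genus of a string manifold $X$ of real dimension $2n$ is
\[
\int_X\exp\Big(\sum_{k\geq2}2\,G_{2k}\,\ch_{2k}(TX)\Big),
\]
where $G_{2k}$ is the Eisenstein series of weight $2k$, normalized to have $q$-coefficient one; see \cite[Section 6.3]{HBJ}. The numbers $\int_X\prod_{k\in J}\ch_{2k}(TX)$ are coordinates on the rational string bordism group, and $G_4$ and $G_6$ generate the ring of rational modular forms. Hence every rational modular form of weight $n$ is the Witten genus of a rational bordism class. Moreover, a projective manifold with ample canonical bundle carries a K\"ahler--Einstein metric by the theorem of Aubin and Yau \cite{Ya}. With Theorem \ref{th:bordism} this proves the following.

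\begin{corollary}\label{co:witten}
For every rational modular form $F$ of even weight $n\geq2$, there is a simply connected K\"ahler--Einstein string manifold of complex dimension $n$ whose Witten genus is a positive integral multiple of $F$.
\end{corollary}

By \cite[Theorems A and B]{NW}, the frame bundle of each of these manifolds $X$ lifts to a non-abelian gerbe for the string 2-group, and this gerbe transgresses to a spin structure on $LX$. So there are K\"ahler manifolds whose loop space is spin and whose expected Dirac index is any given rational modular form, up to a positive factor.

For example, let $n=12$ and let $F$ be the discriminant. The constant term of the Witten genus is the $\hat A$-genus, so $\hat A(X)=0$. By Stolz's theorem \cite{St92}, $X$ admits a Riemannian metric of positive scalar curvature. It is thus a simply connected projective string manifold for which the Dirac operator has index zero, while the Witten genus does not vanish.

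\end{document}
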